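\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\sE}{\mathsf E}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{Arctic curves for the cluster modular group of the dimer model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Iterating a (2-2) cluster modular transformation produces Laurent polynomials with positive coefficients, and hence random height functions. For domino-shuffling these are the height functions of the Aztec diamond. We prove that they have a limit shape and an arctic curve for every Newton polygon, every positive periodic weight and every transformation of infinite order, as predicted by George and Inchiostro. Composing transformations adds their arctic curves. For polygons with six or more sides, the liquid region can have several sheets.
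\end{abstract}

\section{Introduction}

Domino-shuffling grows a random tiling of the Aztec diamond one step at a time, and Jockusch, Propp and Shor \cite{JPS} proved the arctic circle theorem by following this growth. Algebraically, shuffling is the octahedron recurrence. Its iterates are Laurent polynomials whose terms are indexed by tilings \cite{Sp}, and the arctic circle can be read off from their logarithmic derivatives \cite{PS,DFS}. George and Inchiostro \cite{GI} determined the group of all generalized shufflings of a periodic bipartite graph. They predicted that each of its elements of infinite order has an arctic curve of its own. In this paper we prove this prediction.

Let $\Gamma$ be a minimal bipartite torus graph with positive edge-weights, and let $E_1,\dots,E_n$ be the counterclockwise edge vectors of its Newton polygon $N$. Write $\Z^n_0$ and $\R^n_0$ for the vectors with sum zero, and define $j:\R^2\to\R^n_0$ by $j(u)_\rho=\det(E_\rho,u)$. By \cite{GI}, there is a surjective homomorphism $\psi$ from (2-2) cluster transformations to $\Z^n_0/j\Z^2$. When $N$ has an interior lattice point, it identifies this quotient with the (2-2) cluster modular group $G_N$.

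Attach a variable $T_f$ to each face of the lift $\widetilde\Gamma$ of $\Gamma$ to the plane. Cluster transformations produce a cluster variable $T_x$ for each $x\in\Z^n_0$, and the $k$-th iterate of $t$ produces $T_{k\psi(t)}$ (see Section \ref{sec:comb}). We have
\begin{equation}\label{eq:F}
T_x=(\text{a Laurent monomial})\cdot\sum_h a_x(h)\prod_f X_f^{h_f},
\end{equation}
where the $X_f$ are the face variables, $h$ runs over functions from faces to $\Z_{\ge0}$, and $a_x(h)\in\Z_{\geq 0}$. Substituting the face weights of $\Gamma$ gives a \emph{random height function} $h$, with probabilities proportional to $a_x(h)\prod X_f^{h_f}$. For domino-shuffling, $h$ is the height function of a random tiling of the Aztec diamond, measured from the lowest tiling.

We describe the asymptotics of $h$ using the normalized spectral curve $\Sigma$. Its real locus consists of ovals $A_0,\dots,A_g$ and cuts it into two halves, one of which we call $\Sigma^+$. The points at infinity lie on $A_0$, in $n$ consecutive groups. Each $d\in\R^n_0$ determines a differential $\omega_d$ with total residue $d_\rho$ on the $\rho$-th group, and a bounded harmonic function $\phi_d=\frac1\pi\operatorname{Im}\int\omega_d$ on $\Sigma^+$ (see Section \ref{sec:ag}). Fix $\psi\in\R^n_0\setminus j\R^2$. For $u\in\R^2$, put
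\[
d(u)=\psi-j(u),\qquad \omega_u=\omega_{d(u)},\qquad \phi_u=\phi_{d(u)}.
\]
Let $b_u(\lambda)$ be the number of connected components of $\{\phi_u>\lambda\}$, and define
\begin{equation}\label{eq:H}
H(u)=\int_{-\infty}^{\max\phi_u}\bigl(b_u(\lambda)-1\bigr)\,d\lambda .
\end{equation}
Throughout, $h$ is the random height function of $T_{x_k}$, where $x_k=k\psi+O(1)$.

\begin{theorem}[cf. Theorem \ref{thm:shape}]\label{intro:shape}
As $k\to\infty$, the rescaled height function $h/k$ converges uniformly to $H$, in probability.
\end{theorem}

For each real point $p$ of $\Sigma$, there is a unique $u_\psi(p)\in\R^2$ for which $\omega_u$ has a double zero at $p$. We call $\cA_\psi=u_\psi(\Sigma(\R))$ the \emph{arctic curve}. Let $r(u)$ be the number of non-real zeros of $\omega_u$ in $\Sigma^+$. Let $\cE$ be the finite union of the lines on which $d_\rho(u)+\dots+d_\sigma(u)=0$ for a proper interval of indices. The next theorem concerns the mean increments of $h$, which for dimer covers are the edge probabilities.

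\begin{theorem}[cf. Theorem \ref{thm:arctic}]\label{intro:arctic}
For each edge $e$ of $\Gamma$ and almost every $u$, the mean increment of $h$ across a lift of $e$ near $ku$ converges to an explicit limit $H_e(u)$. The function $H_e$ is real-analytic off $\cA_\psi\cup\cE$, and is locally constant there wherever $r=0$. If the two zig-zag paths through $e$ are not antiparallel, then $H_e$ has a square-root singularity at all but finitely many points of $\cA_\psi$.
\end{theorem}

\begin{corollary}\label{cor:hom}
Suppose $N$ has an interior lattice point. Then $t\mapsto u_{\psi(t)}$ is a homomorphism from $G_N$ to the group of maps $\Sigma(\R)\to\R^2$ modulo constants. Its kernel is the torsion subgroup.
\end{corollary}

Each of the $r(u)$ zeros contributes to $H_e(u)$ the edge probability of one liquid Gibbs measure. For dimer covers of a planar domain there is only one such contribution. Here $r(u)$ can exceed one, so that the liquid region has several sheets. In that case we have no planar dimer model, and no Kasteleyn matrix to invert. We work instead with the following exact formula, which is the first part of the proof.

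\begin{theorem}[cf. Theorem \ref{thm:exact}]
Up to an explicit power of $z$, the generating function $\Ex[z^{h_f}]$ equals $\det(1+(z-1)\cK)$, where $\cK$ is a sum of products of two projections attached to a configuration of $n$ flags.
\end{theorem}

The second part of the proof is asymptotic. The traces of $\cK$ are sums of residues on $\Sigma$, and the individual residues can be exponentially large. We regroup them along the tree of level curves of $\operatorname{Re}\int\omega_u$, which exhibits the cancellation for any number of saddle points.

Several ingredients come from earlier work. The theta function weights are due to Fock \cite{Fo}, and their positive theory to Boutillier, Cimasoni and de Tili\`ere \cite{BCdT}. The deformation of flags in Section \ref{sec:flags} is a version of the eruption flows of \cite{SWZ} on the configuration spaces of \cite{FG}. The function $c$ of Section \ref{sec:trop} appears for Grassmannians in \cite{RW,JKS}. The use of double contour integrals goes back to \cite{OR}, and was carried over to higher genus in \cite{BB,BdT}; see also \cite{BoB}. Tau functions for the dimer model are studied in the recent preprint \cite{Tau}. We do not determine the fluctuations of $h$, and our variance bound is not expected to be sharp.

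We now compare our results with what is known for particular polygons.

\paragraph{Quadrilaterals.}
Here $T_x$ is a dimer partition function \cite{Sp}. Arctic curves were computed for special weights in \cite{PS,DFS}, and for general periodic weights on the Aztec diamond in \cite{BB,BdT}.

\paragraph{Hexagons.}
Lai and Musiker \cite{LM} express some of the $T_x$ for $dP_3$ through dimer covers, leaving open those whose contours intersect themselves. The cube and hexahedron recurrences also belong to this polygon. Their arctic curves were found in \cite{PS,Ge,KP}, for initial data that is periodic under the dynamics. We need no such assumption. Example \ref{eg:hex} shows that the liquid region has two sheets in this direction.

\paragraph{Arbitrary polygons.}
The closest earlier work is that of Berggren, Borodin and George \cite{BBG}, who obtain arctic curves for dimer covers of a family of finite subgraphs of $\widetilde\Gamma$. We expect their models to be instances of the one-sheeted case $r\le1$, although we have not checked the dictionary, and we claim no novelty for that case. Our theorems cover every element of $G_N$ of infinite order, with any number of sheets.

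\section{Background}

\paragraph{Notation.}
The indices $\rho,\sigma\in\{1,\dots,n\}$ are called \emph{directions}, and $e_\rho$ is a standard basis vector. The integral length of $E_\rho$ is $|E_\rho|$. The bracket $[\,\cdot\,]$ of a statement is $1$ if it is true and $0$ otherwise. Sign changes of a vector are counted cyclically, ignoring zeros. For $d\in\R^n_0$ and $0\le i<n$, put
\[
s_i(d)=-(d_1+\dots+d_i),\qquad c(d)=\max_i s_i(d).
\]

\subsection{Combinatorial objects}\label{sec:comb}

See \cite{GK,GI} for minimal graphs and elementary transformations.

\paragraph{Labels.}
Draw the zig-zag paths of $\widetilde\Gamma$ in the medial graph. Those of direction $\rho$ are disjoint and cut the plane into strips. Number the strips from right to left, giving the number $0$ to the one containing a fixed face $f_0$. Let $y_\rho(f)$ be the number of the strip containing $f$. The \emph{label} $y(f)$ lies in $\Z^n_0$, and $y(f+\gamma)=y(f)+j(\gamma)$ for $\gamma\in\Z^2$. We use three standard facts.
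\begin{enumerate}
\item[(L1)] The zig-zag paths around a vertex have distinct directions, which occur in the cyclic order of the edges of $N$ \cite{Gu,IU}.
\item[(L2)] For $f\ne f'$, the vector $y(f)-y(f')$ is non-zero and has exactly two sign changes.
\item[(L3)] A spider move exchanges labels of the form $y+e_{\rho_1}+e_{\rho_3}$ and $y+e_{\rho_2}+e_{\rho_4}$, where $\rho_1<\rho_2<\rho_3<\rho_4$. The other four labels $y+e_{\rho_a}+e_{\rho_b}$ are those of the adjacent faces \cite{Po}.
\end{enumerate}
Fact (L2) says that the face labels of a reduced plabic graph are distinct and weakly separated \cite{OPS}. To apply that theorem, intersect $\widetilde\Gamma$ with a very large round disk centered near $f$ and $f'$. The strands separating $f$ from $f'$ then reach the boundary in the cyclic order of their directions.

By (L1), the dual edges can be oriented, alternately in and out at each face, with the following property. If $e$ is dual to an arrow $f\to f'$ and $y(f')-y(f)=e_\rho-e_\sigma$, let $J_e$ be the cyclic interval $[\sigma,\rho)\subset\Z/n\Z$. Then the intervals of the edges at any vertex partition $\Z/n\Z$. For a function $\varphi$ on labels, put
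\[
\mathsf B\varphi(f)=\sum_{f\to f'}\varphi(y(f'))-\sum_{f'\to f}\varphi(y(f')).
\]
A neighbor of $f$ has label $y(f)+e_\rho-e_\sigma$, where $\rho$ is determined by the corner of $f$ at one end of the common edge, and $\sigma$ by the corner at the other end. Each corner belongs to one incoming and one outgoing arrow. Therefore
\begin{equation}\label{eq:add}
\mathsf B\varphi(f)=0\quad\text{if $\varphi$ has the form $\varphi_1(\rho)+\varphi_2(\sigma)$ on the neighbors of $f$.}
\end{equation}

\paragraph{Cluster variables.}
Write $T_{y(f)}=T_f$. A spider move defines a new variable by the octahedron recurrence
\begin{equation}\label{eq:oct}
T_{13}T_{24}=T_{12}T_{34}+T_{14}T_{23},\qquad T_{ab}:=T_{y+e_{\rho_a}+e_{\rho_b}}.
\end{equation}
A lift of a cluster transformation $t$ to the plane adds a fixed vector to all labels. Up to a sign convention, the class of this vector is $\psi(t)$. Since $\psi$ is surjective, every $x\in\Z^n_0$ is reached by some sequence of moves, and we fix one. The resulting variable $T_x$ involves only finitely many mutations.

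Let $X_f=\prod_{f\to f'}T_{f'}\big/\prod_{f'\to f}T_{f'}$. The expansion \eqref{eq:F} is the separation formula of \cite{FZ}. Its coefficients are non-negative by \cite{LS}, and $a_x(0)=1$ by \cite{DWZ}. The face weights of an edge-weight $wt$ are
\[
X_f=\prod_{f'\to f}wt(e)\Big/\prod_{f\to f'}wt(e),
\]
where $e$ is the edge dual to the arrow.

\subsection{Fock's weights}

Let $\Sigma$ be an M-curve of genus $g$ with ovals $A_0,\dots,A_g$, and take $A_1,\dots,A_g$ as $A$-cycles. Let $\theta$ be its theta function and $\sE(p,q)$ its prime form \cite{Fay}. The function $\theta$ is positive and $\Z^g$-periodic on $\R^g$. Divisors of degree zero supported on $A_0$ have real Abel images, and we identify them with these images inside $\theta$.

Suppose that each zig-zag path of $\Gamma$ is assigned a point of $A_0$, its \emph{angle}. Let $\alpha_{\rho,i}$ be the angle of the path between the strips $i-1$ and $i$ of direction $\rho$. For $x\in\Z^n$, define a divisor $D(x)$ by $D(0)=0$ and $D(x)-D(x-e_\rho)=\alpha_{\rho,x_\rho}$.

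\begin{theorem}[Fock \cite{Fo}; Boutillier, Cimasoni and de Tili\`ere \cite{BCdT}]
For every positive weight on $\Gamma$, there are an M-curve $\Sigma$, a vector $\xi\in\R^g$ and angles with the following properties. Angles of different directions are distinct and cyclically ordered by direction. The divisor $D(j(\gamma))$ is principal for all $\gamma\in\Z^2$. The weight is gauge equivalent to
\begin{equation}\label{eq:fock}
wt(e)=\frac{|\sE(\alpha,\beta)|}{\theta(\xi+D(y(f)))\,\theta(\xi+D(y(f')))},
\end{equation}
where $f,f'$ are the faces adjacent to $e$, and $\alpha,\beta$ are the angles of the zig-zag paths through $e$.
\end{theorem}

Choose a base point $*\in A_0$ between the directions $n$ and $1$. It gives a linear order on the angles, compatible with the order of the directions. Let $\Sigma^+$ be the closed half of $\Sigma$ on the left of $A_0$. A \emph{real piece} is a component of $\Sigma(\R)$ with the angles removed.

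\subsection{Differentials and kernels}\label{sec:ag}

For a real divisor $D$ of degree zero supported on the angles, let $\omega_D$ be the differential with simple poles, residue divisor $D$ and zero periods on $A_1,\dots,A_g$. Its other periods are imaginary, so $\operatorname{Re}\int\omega_D$ is single-valued. For $d\in\R^n_0$, let $\omega_d$ be the differential with residue divisor
\[
\sum_\rho\frac{d_\rho}{|E_\rho|}\sum_{i=1}^{|E_\rho|}\alpha_{\rho,i}.
\]
The function $\phi_d=\frac1\pi\operatorname{Im}\int_*\omega_d$ is single-valued on $\Sigma^+$ and constant on real pieces. It equals $s_i(d)$ on the arc $A^{(i)}$ between the directions $i$ and $i+1$, where $A^{(0)}$ contains $*$. When counting zeros, we regard $\omega_d$ as a section of $K_\Sigma(P)$, where $P$ is the set of angles.

Let $\omega_1,\omega_2$ and $\phi_1,\phi_2$ correspond to $d=j(1,0)$ and $d=j(0,1)$. We use two standard properties of Harnack curves.
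\begin{enumerate}
\item[(H1)] Every non-zero real combination of $\omega_1$ and $\omega_2$ has only real, simple zeros.
\item[(H2)] The map $(\phi_1,\phi_2)$ is injective on the set consisting of the interior points of $\Sigma^+$ and the real pieces.
\end{enumerate}
For (H1), convexity of $N$ shows that the residues change sign twice. This forces $|P|-2$ zeros on $A_0$. The vanishing periods force two more on each other oval, which accounts for all the zeros. Property (H2) is the parameterization of slopes of Gibbs measures by the spectral curve \cite{KOS,BCdT}.

By (H1), the Wronskian of $\omega_1$ and $\omega_2$ has no real zero, so $u_\psi(p)$ is well defined. Moreover, $\omega_1/\omega_2$ is real only on $\Sigma(\R)$, and it maps the two halves of $\Sigma$ to opposite half-planes.

For $x\in\Z^n_0$, put $\sE_x(p)=\prod_\alpha\sE(p,\alpha)^{D(x)_\alpha}$ and
\begin{equation}\label{eq:szego}
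S_x(p,q)=\frac{\theta(\xi+D(x)+p-q)}{\theta(\xi+D(x))\,\sE(p,q)}\,\frac{\sE_x(p)}{\sE_x(q)}.
\end{equation}
There is a line bundle $L$ of degree $g-1$, depending only on $\xi$, such that $S_x$ is the Szeg\H o kernel of $L(-D(x))$ \cite{Fay}. Thus $S_x$ is a section of $L(-D(x))$ in $p$ and of $K_\Sigma\otimes L^{-1}(D(x))$ in $q$, apart from a pole $dq/(p-q)$ on the diagonal. The first factor in \eqref{eq:szego} is $O(1/\dist(p,q))$, uniformly in $x$.

Let $e$ be an edge whose two faces $f,f'$, taken in this order, have labels $y,y'$. Then $S_y-S_{y'}$ is regular along the diagonal, and its restriction there is
\[
\eta_e=\omega_{D(y)-D(y')}+\sum_{l=1}^g\Bigl(\partial_l\log\theta(\xi+D(y))-\partial_l\log\theta(\xi+D(y'))\Bigr)\varpi_l,
\]
where the $\varpi_l$ are the normalized holomorphic differentials. This is a real differential that depends only on the image of $e$ in $\Gamma$. Hence $\phi_e=\frac1\pi\operatorname{Im}\int_*\eta_e$ is single-valued on $\Sigma^+$ and constant on real pieces. Along a dual path from $f$ to $f+\gamma$, the theta terms telescope, and
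\begin{equation}\label{eq:tele}
\sum_e\phi_e=-\phi_{j(\gamma)}.
\end{equation}

\section{Distribution of the height at a face}

\subsection{A tropical solution of the recurrence}\label{sec:trop}

\begin{lemma}\label{lem:trop}
\begin{enumerate}
\item With subscripts as in \eqref{eq:oct}, $c_{13}+c_{24}=\min(c_{12}+c_{34},\,c_{14}+c_{23})$.
\item Fix a face $f$ and let $\varphi(y)=c(y-y(f))$. Then $\mathsf B\varphi(f')=[f'=f]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Renumbering the directions cyclically changes $c$ by a linear function. This affects neither statement, so we may renumber freely.

1. Let $m=y+\frac12(e_{\rho_1}+\dots+e_{\rho_4})$, and renumber so that $s_i(m)\le0$ for all $i$. On $[\rho_1,\rho_2)\cup[\rho_3,\rho_4)$ the numbers $s_i(m)$ are half-integers, hence at most $-\frac12$. Suppose $\{a,b\}\ne\{3,4\}$. Then $s_i(y+e_{\rho_a}+e_{\rho_b})-s_i(m)$ is at most $\frac12$ on these two intervals, and at most $0$ elsewhere. So five of the six numbers $c_{ab}$ vanish, and $c_{34}\ge0$. The identity follows.

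2. Suppose first that $f'\ne f$, and put $d=y(f')-y(f)$. By (L2), we can renumber so that $s_i(d)$ is maximal exactly for $1\le i<b$, where $d_1<0<d_b$ and $d_2=\dots=d_{b-1}=0$. Consider a neighbor of $f'$ with label $y(f')+e_\rho-e_\sigma$. The function $s_i(e_\rho-e_\sigma)=[\sigma\le i]-[\rho\le i]$ takes two consecutive values, so
\[
c(d+e_\rho-e_\sigma)-c(d)=\max_{1\le i<b}\bigl([\sigma\le i]-[\rho\le i]\bigr).
\]
The right side equals $[\sigma<b]-[\rho=1]$ unless $1<\rho<\sigma<b$. In that case $d+e_\rho-e_\sigma$ would have four sign changes, contradicting (L2). Therefore $\mathsf B\varphi(f')=0$ by \eqref{eq:add}.

Now let $f'=f$. The neighbor across $e$ has $\varphi=1-[0\in J_e]$ if the arrow leaves $f$, and $\varphi=[0\in J_e]$ if it enters $f$. By cyclic invariance, for every $i$,
\begin{equation}\label{eq:wind}
\mathsf B\varphi(f)=\tfrac12|\partial f|-\#\{e\in\partial f: i\in J_e\}.
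\end{equation}
The edges with $i\in J_e$ form a dimer cover, so \eqref{eq:wind} is non-negative. If it vanished, the two intervals at each corner of $f$ would cover $\Z/n\Z$. All vertices of $f$ would then have degree two, which is impossible. So \eqref{eq:wind} is at least $1$. Its sum over the faces of $\Gamma$ is the number of edges minus the number of vertices, which is the number of faces. Hence it equals $1$ at every face.
\end{proof}

\subsection{Deforming a configuration of flags}\label{sec:flags}

Let $M$ be large enough that all the labels involved in computing $T_x$, and the labels of the faces under consideration and their neighbors, lie in $(-M,M)^n$. Let $V$ be a complex vector space of dimension $nM$ with vectors $v_{\rho,i}$, for $-M<i\le M$. Define
\[
T_x(v)=\det\bigl(v_{\rho,i}: i\le x_\rho\bigr),
\]
with the columns in lexicographic order, and assume that these determinants are non-zero. They satisfy \eqref{eq:oct}, which is a Pl\"ucker relation, so they satisfy \eqref{eq:F}.

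Let $V_\rho^a$ be the span of the $v_{\rho,i}$ with $i\le a$. Let $\Pi^x_\rho$ be the projections associated with the decomposition $V=\bigoplus_\rho V_\rho^{x_\rho}$.

\begin{theorem}\label{thm:exact}
Suppose that the face variables $X_f(v)$ are positive, and let $h$ be the corresponding random height function of $T_x$. Let $f$ be a face with label $y$, and put $d=x-y$. Then
\[
\Ex[z^{h_f}]=z^{-c(d)}\det\bigl(1+(z-1)\cK\bigr),\qquad
\cK=\sum_{\substack{\sigma<\rho\\ d_\sigma<0<d_\rho}}\Pi^y_\sigma\Pi^x_\rho .
\]
If $d$ has at most two sign changes, then $h_f=0$.
\end{theorem}

\begin{proof}
Define a new configuration by
\begin{equation}\label{eq:erupt}
v^z_{\rho,i}=B_\rho v_{\rho,i},\qquad B_\rho=1+(z-1)\sum_{\sigma<\rho}\Pi^y_\sigma .
\end{equation}
Then $T_x(v^z)/T_x(v)=\det\bigl(\sum_\rho B_\rho\Pi^x_\rho\bigr)$. Let $V_0=\bigoplus_\rho V_\rho^{\min(x_\rho,y_\rho)}$. For $\sigma\ne\rho$, the operator $\Pi^y_\sigma\Pi^x_\rho$ kills $V_0$, and it induces zero on $V/V_0$ unless $d_\sigma<0<d_\rho$. Therefore
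\begin{equation}\label{eq:ratio}
\frac{T_x(v^z)}{T_x(v)}=\det\bigl(1+(z-1)\cK\bigr)
=\det{}_{V/V_0}\Bigl(\sum_{d_\sigma<0<d_\rho}z^{[\sigma<\rho]}\,\Pi^y_\sigma\Pi^x_\rho\Bigr).
\end{equation}
On $V/V_0$, the projections $\Pi^y_\sigma$ and $\Pi^x_\rho$ that appear here have ranks $|d_\sigma|$ and $d_\rho$.

Suppose that $d$ has at most two sign changes. Its signs then come in blocks $(-,+,-)$ or $(+,-,+)$, some of which may be empty. In the first case $[\sigma<\rho]$ depends only on $\sigma$, and in the second only on $\rho$. So \eqref{eq:ratio} is a power of $z$. The exponent is the total size of the first negative block in the first case, and of the last positive block in the second. In both cases this is $c(d)$.

By (L2), this applies when $x$ is the label of any face $f'$. Thus the deformation multiplies $T_{f'}$ by $z^{c(y(f')-y)}$. By part 2 of Lemma \ref{lem:trop}, it multiplies $X_f$ by $z$ and fixes the other face variables. For general $x$, equation \eqref{eq:F} therefore gives
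\[
T_x(v^z)/T_x(v)=z^{o(x)}\,\Ex[z^{h_f}],
\]
where $z^{o(x)}$ is the factor acquired by the monomial in \eqref{eq:F}.

Since $a_x(0)=1$, the number $o(x)$ is the order at $z=0$ of the Laurent polynomial $T_x$ evaluated at $T_{f'}=z^{c(y(f')-y)}$. There is no cancellation in \eqref{eq:oct}, so these orders satisfy the recurrence in part 1 of Lemma \ref{lem:trop}. They agree with $c(\,\cdot-y)$ on the initial labels. By induction on the number of moves, $o(x)=c(x-y)$.
\end{proof}

\begin{lemma}\label{lem:lip}
In the setting of Theorem \ref{thm:exact}, there is a constant $C$, depending only on $n$, such that $|h_f-h_{f'}|\le C$ almost surely for adjacent faces $f,f'$.
\end{lemma}

\begin{proof}
Let $y,y'$ be the labels of $f,f'$. Apply \eqref{eq:erupt} at $y'$ with parameter $z^{-1}$. Then apply it to the resulting configuration at $y$ with parameter $z$. By the proof above, this multiplies $T_x$ by
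\begin{equation}\label{eq:two}
z^{c(x-y)-c(x-y')}\,\Ex[z^{h_f-h_{f'}}].
\end{equation}
The vectors of direction $\rho$ are multiplied by the product $G_\rho$ of the two operators. These operators act on $V_\sigma^{\min(y_\sigma,y'_\sigma)}$ by the inverse scalars $z^{\mp[\sigma<\rho]}$. The sum of these subspaces is a hyperplane, so $G_\rho-1$ has rank at most one.

The second operator is diagonal in the basis indexed by $y$ of the intermediate configuration. Only one vector of this basis depends on $z$, and it is affine in $z^{-1}$. The determinant of the basis is a monomial in $z$. So the entries of $G_\rho$ are Laurent polynomials whose exponents are bounded by an absolute constant.

Now \eqref{eq:two} equals $\det\bigl(1+\sum_\rho(G_\rho-1)\Pi^x_\rho\bigr)$, and the sum has rank at most $n$. Hence the exponents in \eqref{eq:two} are $O(n)$. Finally, $|c(x-y)-c(x-y')|\le1$.
\end{proof}

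\subsection{The flags of the spectral curve}

Let $L'=L(-D(-M,\dots,-M))$. The space $V=H^0(\Sigma,L')^*$ has dimension $nM$. Let $v_{\rho,i}$ be the functional that takes the Taylor coefficient at $\alpha_{\rho,i}$ whose order is the number of indices $i'\in(-M,i)$ with $\alpha_{\rho,i'}=\alpha_{\rho,i}$.

Fay's formula \cite{Fay} expresses the determinant of a basis of sections at $nM$ points as the product of a theta function, the prime forms of all pairs of points, and one factor for each point. Letting points collide as needed, we obtain
\[
T_x(v)=\theta(\xi+D(x))\prod_\rho C_\rho(x_\rho)\prod_{\rho<\sigma}\ \prod_{\substack{-M<i\le x_\rho\\ -M<i'\le x_\sigma}}|\sE(\alpha_{\rho,i},\alpha_{\sigma,i'})|,
\]
with non-zero constants $C_\rho(x_\rho)$. In particular $T_x(v)\neq0$.

For the neighbor $f'$ of $f$ across $e$, the determinant $T_{f'}(v)$ is $\theta(\xi+D(y(f')))/|\sE(\alpha,\beta)|$ times factors that depend on only one of the two corners. These factors cancel in $X_f(v)$, as in \eqref{eq:add}. Therefore the $X_f(v)$ are the face weights of \eqref{eq:fock}, and Section \ref{sec:flags} applies to our random height function.

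By the residue theorem, the transpose of $\Pi^x_\rho$ is the interpolation operator
\[
s\longmapsto\sum_{\alpha\text{ of direction }\rho}\ \Res_{q=\alpha}S_x(\,\cdot\,,q)\,s(q).
\]
Call an angle of direction $\rho$ \emph{positive} or \emph{negative} according to the sign of $d_\rho$. From now on, $\alpha,\alpha'$ run over positive angles and $\beta,\beta'$ over negative ones. Differentiating the formula of Theorem \ref{thm:exact} gives
\begin{equation}\label{eq:mom}
\Ex h_f=\tr\cK-c(x-y),\qquad \Var h_f=\tr\cK-\tr\cK^2,
\end{equation}
where
\begin{align}
\tr\cK&=\sum_{\beta<\alpha}\ \Res_{p=\alpha,\ q=\beta}S_y(p,q)S_x(q,p),\label{eq:tr1}\\
\tr\cK^2&=\sum_{\beta<\alpha}\ \sum_{\beta'<\alpha'}\ \Res_{\substack{p=\alpha,\ q=\beta\\ p'=\alpha',\ q'=\beta'}}S_y(p,q)S_x(q,p')S_y(p',q')S_x(q',p).\label{eq:tr2}
\end{align}
Apart from the diagonals, these integrands have poles in $p,p'$ only at positive angles, and in $q,q'$ only at negative angles.

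\section{Asymptotics of the residue sums}

\subsection{The function $H$}

The function $\phi_u$ has no local extremum in the interior of $\Sigma^+$. It has none along $A_1,\dots,A_g$ either, because its normal derivative has integral zero on each of them. On $A_0$ it is monotone across the angles of any one direction. So every component of $\{\phi_u>\lambda\}$ contains one of the arcs $A^{(i)}$.

Let $\mu_i$ be the supremum of $\min\phi_u$ over paths from $A^{(i)}$ to $A^{(0)}\cup\dots\cup A^{(i-1)}$. Counting each component by the first of these arcs that it contains gives
\[
H(u)=\sum_{i=1}^{n-1}\bigl(s_i(d(u))-\mu_i\bigr)-c(d(u)).
\]
Each $\mu_i$ is Lipschitz in $u$, so $H$ is Lipschitz. If $d(u)$ has two sign changes, then $b_u\le1$ and $H(u)=0$. This holds for all large $u$, by convexity of $N$.

Suppose $u\notin\cA_\psi\cup\cE$. The zeros of $\omega_u$ cut each real piece $A$ into intervals. Let $\nu_A$ be the number of those along which $\phi_u$ increases into $\Sigma^+$. Let $A_{\max}$ be the piece on which $\phi_u$ is largest. Define the formal sum
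\begin{equation}\label{eq:Z}
Z_u=\sum_A(1-\nu_A)\,A-A_{\max}-\sum_\zeta\zeta,
\end{equation}
where $\zeta$ runs over the non-real zeros of $\omega_u$ in $\Sigma^+$, with multiplicity. The coefficients of the real pieces are locally constant in $u$.

Call $u\notin\cE$ \emph{generic} if the zeros of $\omega_u$ are simple and $\phi_u$ takes pairwise distinct values on the real pieces and the points $\zeta$.

\begin{lemma}\label{lem:morse}
Almost every $u$ is generic. For generic $u$, the number $b_u(\lambda)-[\lambda<\max\phi_u]$ is the sum of the coefficients of the terms of $Z_u$ at which $\phi_u>\lambda$. Consequently $Z_u$ has degree zero, and
\[
H(u)=\phi_u(Z_u),\qquad \partial_\gamma H(u)=-\phi_{j(\gamma)}(Z_u).
\]
\end{lemma}

\begin{proof}
Fix the first coordinate of $u$. By (H1), $\omega_1$ and $\omega_2$ have no common zero, so $\omega_u$ has a multiple zero for only finitely many values of the second coordinate, except possibly for finitely many values of the first. Now let $a$ be a real piece or a moving zero $\zeta(u)$. Since $d\phi_u$ vanishes at $\zeta(u)$, the gradient of $u\mapsto\phi_u(a)$ is $-(\phi_1(a),\phi_2(a))$. By (H2), these gradients are distinct for distinct $a$. So two values coincide only along curves.

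As $\lambda$ decreases, the number $b_u(\lambda)$ changes only at the values $\phi_u(a)$. Near $a$, the set $\{\phi_u>\phi_u(a)\}$ has $\nu$ sectors, where $\nu=\nu_A$ for a real piece and $\nu=2$ for a zero $\zeta$. These sectors lie in different components. Otherwise a curve on which $\phi_u\ge\phi_u(a)$ would enclose smaller values, contradicting the minimum principle. When $\lambda$ passes $\phi_u(a)$, these $\nu$ components are replaced by a single one. So $b_u$ increases by $1-\nu$, as claimed.

Letting $\lambda\to-\infty$ shows that the degree is zero, and integrating over $\lambda$ gives $H(u)=\phi_u(Z_u)$. The formula for the derivative follows from the gradients computed above.
\end{proof}

Only the arcs on which $\phi_u$ has a local maximum contribute positively to $Z_u$. Hence
\[
r(u)\le\tfrac12\#\{\text{sign changes of }d(u)\}-1 .
\]
In particular, there is at most one sheet when $n\le5$.

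\subsection{The tree of level curves}

Fix $u\notin\cE$, and let $y$ be the label of a face at bounded distance from $ku$. Then $x-y=k\,d(u)+O(1)$, so for large $k$ the signs of the angles are those given by $d(u)$. The harmonic function $U=-\operatorname{Re}\int\omega_u$ tends to $+\infty$ at positive angles and to $-\infty$ at negative ones. On compact sets containing no angle,
\begin{equation}\label{eq:est}
\log|\sE_y/\sE_x|=kU+O(1),
\end{equation}
up to an additive constant that cancels in our integrands.

Glue disks to $\Sigma^+$ along $A_1,\dots,A_g$ to obtain a closed disk $\Delta$, and extend $U$ harmonically over the new disks. The extension is continuous and piecewise real-analytic. Since $U$ is symmetric under the real involution, the extension has no local extrema other than the angles. Collapsing each component of each level set to a point therefore turns $\Delta$ into a finite tree whose leaves are the angles. We root this tree at the image of $*$.

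A \emph{wall} is a level component corresponding to the root or to a branch point. The \emph{pockets} of a wall are the components of its complement that do not contain $*$. Each pocket meets $A_0$ in an interval, so the pockets of a wall are linearly ordered. Any two pockets, of the same wall or not, are nested or disjoint.

A \emph{pair} $(Q,Q')$ consists of two pockets $Q<Q'$ of the same wall. Two leaves have a unique last common ancestor, so
\begin{equation}\label{eq:tree}
[\beta<\alpha]=\sum_{(Q,Q')}[\beta\in Q]\,[\alpha\in Q'].
\end{equation}
We also write $Q$ for the region of $\Sigma$ formed by $Q\cap\Sigma^+$ and its mirror image. For a pair, $\partial Q$ and $\partial Q'$ lie in the same level set of $U$. This is the reason for regrouping the residues by \eqref{eq:tree}.

Away from finitely many points, a wall is made of arcs with a lower and an upper side. Let $\Lambda$ be the union of those arcs in $\Sigma^+$ whose lower side $Q$ and upper side $Q'$ form a pair $(Q,Q')$. Orient $\Lambda$ so that $\phi_u$ increases along it.

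\begin{lemma}\label{lem:chain}
Let $u$ be generic. After collapsing each real piece to a point, we have
\[
\partial\Lambda=Z_u+A_{\max}-A^{(0)}.
\]
\end{lemma}

\begin{proof}
Let $\lambda$ differ from the values of $\phi_u$ on the real pieces and at the zeros of $\omega_u$. The set $\{\phi_u=\lambda\}$ consists of gradient lines of $U$, each running from a negative angle $\beta$ to a positive angle $\alpha$. Such a line crosses each wall at most once. By \eqref{eq:tree}, it meets $\Lambda$ once if $\beta<\alpha$, and not at all otherwise.

The function $\phi_u$ steps up at negative angles. So $\beta<\alpha$ holds exactly when $\phi_u>\lambda$ on the side of the line facing away from $*$. Each component of $\{\phi_u>\lambda\}$ not containing $*$ is separated from $*$ by exactly one of its boundary lines. Therefore $\Lambda$ has $b_u(\lambda)-[\lambda<0]$ points with $\phi_u=\lambda$.

The boundary of $\Lambda$ is supported on the real pieces and the zeros of $\omega_u$, where $\phi_u$ takes distinct values. Its coefficients are therefore the jumps of this count, which are given by Lemma \ref{lem:morse}.
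\end{proof}

\subsection{The mean increments}

\begin{proposition}\label{prop:mean}
Let $u$ be generic, and let $f,f'$ be the faces adjacent to a lift of $e$ at bounded distance from $ku$. Then $\Ex[h_{f'}-h_f]\to\phi_e(Z_u)$.
\end{proposition}

\begin{proof}
Let $y,y'$ be the labels of $f,f'$, and put
\[
\kappa(p,q)=(S_{y'}-S_y)(p,q)\,S_x(q,p).
\]
As a form in $p$, it has a simple pole at $p=q$ with residue $\eta_e(q)$. By \eqref{eq:tr1} and \eqref{eq:tree}, the increment of $\tr\cK$ is the sum over pairs $(Q,Q')$ of the residues of $\kappa$ at $\alpha\in Q'$ and $\beta\in Q$.

Fix a pair, and let $\ell$ be the level of its wall. Choose a real-analytic metric on $\Sigma$ that is invariant under the involution. Move $\partial Q'$ for a short time along the downward gradient flow of $U$, and let $Q'_-$ be the region bounded by the new curve. Applying the residue theorem in $p$ and then in $q$ gives
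\[
\sum_{\beta\in Q,\ \alpha\in Q'}\Res\kappa
=\frac1{(2\pi i)^2}\oint_{q\in\partial Q}\oint_{p\in\partial Q'_-}\kappa\;-\;\frac1{2\pi i}\int_{\partial Q\cap Q'_-}\eta_e .
\]

By \eqref{eq:est}, the double integrand is at most $Ce^{k(U(p)-\ell)}/\dist(p,q)$. We have $U<\ell$ on $\partial Q'_-$, except at finitely many critical points. Since $\dist(p,\partial Q)$ is at least a constant times $|U(p)-\ell|$,
\[
\int_{\partial Q}\frac{|dq|}{\dist(p,q)}\le C\bigl(1+\bigl|\log|U(p)-\ell|\bigr|\bigr).
\]
The right side is integrable over $\partial Q'_-$, because $U-\ell$ is analytic and not identically zero on each arc. By dominated convergence, the double integral tends to zero.

A non-critical point of $\partial Q$ lies in $Q'_-$ exactly when its upper side is $Q'$. Its lower side is then $Q$. Along such arcs, $\phi_u$ decreases in the boundary orientation of $Q$. Combining each arc with its mirror image and summing over pairs, we find that the increment of $\tr\cK$ tends to
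\[
\frac1\pi\operatorname{Im}\int_\Lambda\eta_e=\phi_e(\partial\Lambda)=\phi_e(Z_u)+\phi_e(A_{\max}).
\]
Here we used Lemma \ref{lem:chain} and $\phi_e(A^{(0)})=0$.

Finally, let $A_{\max}=A^{(i)}$. Since $u\notin\cE$, for large $k$ we have
\[
c(x-y')-c(x-y)=s_i(y-y')=\phi_e(A_{\max}).
\]
The proposition now follows from \eqref{eq:mom}.
\end{proof}

\subsection{The variance}

\begin{proposition}\label{prop:var}
If $u\notin\cE$ and $f$ is at bounded distance from $ku$, then $\Var h_f=O(k\log^3k)$.
\end{proposition}

\begin{proof}
By \eqref{eq:ratio}, the polynomial $\det(1+(z-1)\cK)$ has degree $O(k)$. Its coefficients are non-negative and sum to one, so $\tr\cK=O(k)$. It remains to bound $\tr\cK^2$.

For a pocket $Q$ of a wall at level $\ell$ and a small $\delta>0$, let $Q^\delta\subset Q$ be the region cut off by the adjacent level curve $|U-\ell|=\delta$. Apply \eqref{eq:tree} to both sums in \eqref{eq:tr2}. Consider the term indexed by the pairs $(Q_1,Q_2)$ and $(Q_3,Q_4)$. We claim that it equals $(2\pi i)^{-4}$ times the integral of the same integrand over
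\[
q\in\partial Q_1^{1/k},\qquad p\in\partial Q_2^{2/k},\qquad q'\in\partial Q_3^{1/k},\qquad p'\in\partial Q_4^{2/k}.
\]

To see this, shrink the four contours to small circles around the angles, treating inner contours first. The two pockets of a pair are disjoint, so the only diagonal poles that can be crossed are those of the factors $S_x$. Suppose, for example, that the region of $p'$ lies inside the region of $q$. The residue at $q=p'$ depends on $p'$ through
\[
S_y(p,p')\,S_y(p',q').
\]
The factors $\sE_y(p')$ cancel in this product. Neither $p$ nor $q'$ lies in the region of $p'$, since $Q_2$ is disjoint from $Q_1$ and $Q_3$ is disjoint from $Q_4$. So the product is holomorphic in that region, and its integral over $p'$ vanishes. The other three possible nestings are treated in the same way. This proves the claim.

On these contours, $U(p)-U(q)$ and $U(p')-U(q')$ are $O(1/k)$. By \eqref{eq:est}, the integrand is at most
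\[
\frac{C}{\dist(p,q)\dist(q,p')\dist(p',q')\dist(q',p)}.
\]
Each of these distances is at least $1/(Ck)$. Indeed, contours from different walls stay a fixed distance apart. Contours from different pockets of one wall are separated by that wall, and contours from the same pocket lie at levels that differ by $1/k$.

The level curves of $U$ have length $O(R)$ in any ball of radius $R$, uniformly in the level. Bound one of the four factors by $Ck$. The other three can then be integrated in turn, and each contributes $O(\log k)$.
\end{proof}

\section{Proof of Theorems \ref{intro:shape} and \ref{intro:arctic}}

We identify each face with a point in it, chosen periodically.

\begin{theorem}\label{thm:shape}
For every $\varepsilon>0$,
\[
\mathbb P\Bigl(\sup_f\bigl|h_f/k-H(f/k)\bigr|>\varepsilon\Bigr)\longrightarrow0\qquad\text{as }k\to\infty.
\]
\end{theorem}

\begin{proof}
Outside a fixed large disk, $H$ vanishes. So does $h_f$ when $f/k$ lies outside this disk, by the last statement of Theorem \ref{thm:exact}.

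Let $\gamma=(1,0)$ and $f=f_0+\lfloor ku\rfloor$. For generic $u$, Proposition \ref{prop:mean}, equation \eqref{eq:tele} and Lemma \ref{lem:morse} give
\[
\Ex[h_{f+\gamma}-h_f]\longrightarrow-\phi_{j(\gamma)}(Z_u)=\partial_\gamma H(u).
\]
These increments are uniformly bounded by Lemma \ref{lem:lip}, and $H$ is Lipschitz. Sum them along a horizontal line, starting outside the disk. By dominated convergence, $\Ex h_f/k\to H(u)$ for all $u$ on almost every horizontal line.

By Proposition \ref{prop:var} and Chebyshev's inequality, $h_f/k\to H(u)$ in probability for a dense set of $u$. Apply this to a fine finite net in the disk. Lemma \ref{lem:lip} then gives uniform convergence.
\end{proof}

\begin{theorem}\label{thm:arctic}
Define $H_e(u)=\phi_e(Z_u)$ for $u\notin\cA_\psi\cup\cE$.
\begin{enumerate}
\item For almost every $u$, the mean increment of $h$ across any lift of $e$ at bounded distance from $ku$ tends to $H_e(u)$.
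\item On each component of the complement of $\cA_\psi\cup\cE$, the functions $H_e$ and $H$ are real-analytic. If $r=0$ on the component, then $H_e$ is constant and $H$ is affine there.
\item Suppose that the zig-zag paths through $e$ are not antiparallel. Near all but finitely many points of $\cA_\psi$, and on one side of the curve, $H_e$ is the sum of a function that is analytic across the curve and a term comparable to $\pm\dist(u,\cA_\psi)^{1/2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part 1 is Proposition \ref{prop:mean}. For part 2, the identity $H(u)=\phi_u(Z_u)$ extends from generic $u$ to each component by continuity. The coefficients of the real pieces in \eqref{eq:Z} are constant on the component. The sum over the zeros $\zeta$ is analytic in $u$, even where zeros collide, because it can be written locally as the imaginary part of a contour integral.

For part 3, consider the map
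\[
\Phi=(\omega_\psi:\omega_1:\omega_2):\Sigma\to\mathbb P^2 .
\]
Its image $C'$ is not a line, since $\psi\notin j\R^2$. The zeros of $\omega_u$ are the preimages of the points of $C'$ on a line $\ell_u$, and $\cA_\psi$ lies in the dual curve of $C'$. The dual curve is irreducible and is not a line, so $\cA_\psi$ meets $\cE$ in a finite set.

Let $\operatorname{Tr}\eta_e$ be the trace of $\eta_e$ under the map from $\Sigma$ to the normalization of $C'$. The differential $\eta_e$ has two poles, at the angles of $e$. The value of $\omega_1/\omega_2$ at an angle determines the slope of the corresponding edge of $N$. By hypothesis the two slopes differ, so the poles lie in different fibers. Therefore $\operatorname{Tr}\eta_e\neq0$.

For all but finitely many $u_0\in\cA_\psi$, the line $\ell_{u_0}$ is simply tangent to $C'$ at one real point $w_0$ and is transverse to $C'$ elsewhere. We may also assume that it avoids the singular points of $C'$, the branch values, and the zeros and poles of $\operatorname{Tr}\eta_e$. All preimages of $w_0$ are real, because $\omega_1/\omega_2$ is real there.

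For $u$ on one side of $\cA_\psi$, the line $\ell_u$ meets $C'$ near $w_0$ in two conjugate points $w(u)$ and $\overline{w(u)}$. In a real local coordinate, their imaginary parts are comparable to $\pm\dist(u,\cA_\psi)^{1/2}$. The sign of $\operatorname{Im}(\omega_1/\omega_2)$ distinguishes the two halves of $\Sigma$. So we may assume that the entire fiber over $w(u)$ lies in $\Sigma^+$, and that the fiber over $\overline{w(u)}$ lies in the other half.

All other zeros of $\omega_u$ move analytically across the curve. Hence, on this side,
\[
H_e(u)=(\text{analytic})-\frac1\pi\operatorname{Im}\int_{w_0}^{w(u)}\operatorname{Tr}\eta_e .
\]
The differential $\operatorname{Tr}\eta_e$ is real and does not vanish at $w_0$. So the last term is comparable to $\pm\operatorname{Im}w(u)$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hom}]
The point $u_\psi(p)$ solves two linear equations whose right sides are linear in $\psi$. So $\psi\mapsto u_\psi$ is linear, and it sends $j(\gamma)$ to the constant map $\gamma$. Conversely, if $u_\psi$ is a constant $u$, then $\omega_u$ vanishes along $\Sigma(\R)$, so $\psi=j(u)$. An integer vector lies in $j\R^2$ exactly when its class in $\Z^n_0/j\Z^2\cong G_N$ is torsion.
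\end{proof}

In the two examples below, $\Sigma^+$ is the unit disk and the angles are the $n$-th roots of unity $\alpha_\rho$. We take $\psi_\rho=\alpha_\rho^{n/2}=\pm1$, and use a complex linear coordinate $a$ on $\R^2$ in which $j(u)_\rho=2\operatorname{Re}(a\bar\alpha_\rho)$.

\begin{example}[Domino-shuffling]
For the square,
\[
\omega_u=\frac{4(\zeta-\bar a-a\zeta^2)}{\zeta^4-1}\,d\zeta .
\]
The arctic curve is the circle $|a|=\frac12$, which is inscribed in the square bounded by the lines $d_\rho(u)=0$. Inside it, $r=1$.
\end{example}

\begin{example}[The direction of the cube recurrence]\label{eg:hex}
For the $dP_3$ hexagon,
\[
\omega_u=\frac{6(\zeta^2-\bar a-a\zeta^4)}{\zeta^6-1}\,d\zeta .
\]
The arctic curve is again the circle $|a|=\frac12$, now traversed twice and inscribed in a triangle, as for groves \cite{PS}. Inside it there are two zeros $\pm\zeta$ in the disk, so $r=2$.

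The differential $\omega_u$ is odd under $\zeta\mapsto-\zeta$. The contributions of the two sheets to $H$ therefore add up to the affine function $-2\phi_u(0)$, and $H$ is piecewise affine even in the liquid region. Nevertheless, by Theorem \ref{thm:arctic}, the increments $H_e$ are singular along the circle. This is why we characterize the arctic curve through $H_e$ rather than through $H$.
\end{example}

\section{Other interpretations of the limit shape}

The following two remarks are not used in the proofs.

\subsection{Electrical current}
Regard $\Sigma^+$ as a conducting plate with insulated boundary. Inject current at the negative angles and remove it at the positive ones, in the amounts given by the residues of $\omega_u$. The lines of current are the level curves of $\phi_u$. By the proof of Lemma \ref{lem:chain}, $H(u)+c(d(u))$ is the total current flowing from an angle $\beta$ to a later angle $\alpha$. Every way of transporting the sources to the sinks sends at least $c(d(u))$ in this direction. The limit shape is the excess sent by the electrical flow.

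\subsection{Gibbs measures}
By the local formula of \cite{BCdT}, the number $\phi_e(p)$ is, up to a sign and an additive constant, the probability of $e$ under the Gibbs measure attached to $p\in\Sigma^+$. This measure is frozen on $A_0$, gaseous on the other ovals and liquid in the interior. So $H_e(u)=\phi_e(Z_u)$ is a signed sum of edge probabilities of Gibbs measures, $r(u)$ of which are liquid. It is natural to expect that the gradient of $h$ converges locally in law to a corresponding sum of independent dimer models. We have proved this only for the means.

\end{document}
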